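\documentclass[11pt]{article}
\usepackage{lmodern}
\usepackage[a4paper, margin=1in]{geometry}
\usepackage[skins,breakable]{tcolorbox}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{thmtools,thm-restate}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\newcommand{\bE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cut}[1]{\Vert #1\Vert_{\square}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\MIS}{\textsf{MIS}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}

\title{Deterministic Streaming Algorithms for\\
\textsf{Maximal Independent Set} Need Exponentially More Passes}
\author{Claude}
\date{Autonomous unpublished manuscript}

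\begin{document}
\maketitle

\begin{abstract}
We consider the problem of finding a maximal independent set in an $n$-vertex graph whose edges arrive in a stream that may be read several times.

\medskip
With randomness, $\Theta(\log\log n)$ passes are necessary and sufficient in $\tilde O(n)$ space, and $\Theta(\log(1/\delta))$ passes in $n^{1+\delta}$ space [Ahn et al., ICML'15; Assadi et al., STOC'24]. No stronger lower bound was known for deterministic algorithms.

\medskip
We prove that deterministic $p$-pass algorithms need $n^{1+1/p-o(1)}$ bits, and that in $\tilde O(n)$ space they need $\Omega(\sqrt{\log n/\log\log n})$ passes. This is an exponential separation. We also give a deterministic algorithm using $O(n^{1+\delta})$ bits and $O(1/\delta^2)$ passes, so the lower bound on the number of passes is tight up to a polynomial. For the $p$-round communication game behind the lower bound, we determine the deterministic complexity to be $n^{1+\Theta(1/p)}$.
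\end{abstract}

\section{Introduction}

Throughout, the input is a simple undirected graph $G=(V,E)$ on $n$ vertices. A \textsf{Maximal Independent Set} (\MIS) is a set of pairwise non-adjacent vertices to which every other vertex is adjacent.

We work with \textbf{Insertion-Only Graph Streams}. The algorithm knows $V$, reads the edges in an adversarial order, and may make $p$ \textbf{passes} over this order. It is charged for memory but not for time, and is called \textbf{semi-streaming} if it uses $\tilde O(n)=n\cdot\mathrm{polylog}(n)$ bits.

A recent line of work asks how much streaming algorithms for independent sets owe to randomness. Assadi, Chen and Sun \cite{acs22} showed that randomness is essential for colouring with few colours, and Ye \cite{y25} showed the same for finding independent sets of size about $n/\Delta$, where $\Delta$ is the maximum degree. Most recently, Diddapur \cite{d26} proved that a deterministic $\beta$-approximation of the maximum independent set or clique needs $\tilde\Omega(n^2/\beta)$ bits for $\beta$ up to about $\sqrt n$, whereas $\tilde O(n^2/\beta^2)$ bits suffice with randomness \cite{hssw12}. All three lower bounds concern a single pass.

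For \MIS, one pass shows no such difference, as even randomised algorithms need $\Omega(n^2)$ bits \cite{ack19,cdk19}. Here the quantity of interest is the number of passes. The algorithm of Ahn et al.\ \cite{acgmw15} uses $O(\log\log n)$ passes in semi-streaming space, and $O(\log(1/\delta))$ passes in space $n^{1+\delta}$. Assadi, Konrad, Naidu and Sundaresan \cite{akns24} proved this optimal, by showing that $p$ passes require $n^{1+1/(2^p-1)-o(1)}$ bits.

The algorithm depends on a random ordering of the vertices. To our knowledge, however, the bound of \cite{akns24} is also the best one known against deterministic algorithms. This raises the following question:
\[
\text{How many passes does it take to find an \MIS{} without randomness?}
\]

\subsection{Our Contributions}

Our main result is that it takes exponentially more.

\begin{restatable}{theorem}{LOWER}\label{thm: lower}
There are constants $c,C>0$ such that the following holds for all sufficiently large $\Delta\le n$ and all $1\le p\le c\sqrt{\log\Delta/\log\log\Delta}$. Every deterministic $p$-pass algorithm that finds an \MIS{} in $n$-vertex graphs of maximum degree at most $\Delta$ uses at least
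\[
n\cdot\Delta^{1/p}\cdot 2^{-C\sqrt{\log\Delta\log\log\Delta}}
\]
bits. In particular, deterministic semi-streaming algorithms need $\Omega(\sqrt{\log n/\log\log n})$ passes.
\end{restatable}

For $\Delta=n$ this replaces the exponent $1/(2^p-1)$ by $1/p$, an improvement for every $p\ge2$. Thus space $n^{1+\delta}$ requires $\Omega(1/\delta)$ passes. We next show that the truth is polynomial in $1/\delta$.

\begin{restatable}{theorem}{UPPER}\label{thm: upper}
For $70\log\log n/\log n\le\delta\le1$, there is a deterministic algorithm that finds an \MIS{} using $O(1/\delta^2)$ passes and $O(n^{1+\delta})$ bits.
\end{restatable}

The algorithm takes exponential time, but its space bound includes all working memory. We know of no earlier deterministic algorithm with $O(1)$ passes and $n^{2-\Omega(1)}$ bits. The number of passes is now understood as follows.

\begin{center}
\renewcommand{\arraystretch}{1.3}
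\begin{tabular}{l|cc}
 & Space $n^{1+\delta}$, small fixed $\delta$ & Space $\tilde O(n)$\\ \hline
Randomised \cite{acgmw15,akns24} & $\Theta(\log(1/\delta))$ & $\Theta(\log\log n)$\\
Deterministic, Theorem \ref{thm: lower} & $\Omega(1/\delta)$ & $\Omega((\log n/\log\log n)^{1/2})$\\
Deterministic, Theorem \ref{thm: upper} & $O(1/\delta^2)$ & $O((\log n/\log\log n)^{2})$
\end{tabular}
\end{center}

We leave the polynomial gaps between the last two rows open. In the communication model we obtain a tight answer. Theorem \ref{thm: lower} is proved for a game with $p$ rounds and $2p+2$ players, and the next theorem shows that this game has complexity $n^{1+\Theta(1/p)}$ whenever $p=o(\sqrt{\log n/\log\log n})$.

\begin{restatable}{theorem}{COMM}\label{thm: comm}
For $70\log\log n/\log n\le\delta\le1$ and any $t\le\log n$, there is a deterministic $t$-player protocol that finds an \MIS{} in $O(1/\delta)$ rounds with messages of $O(n^{1+\delta})$ bits.
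\end{restatable}

\subsection{Related Work}

\paragraph{Deterministic Lower Bounds.}
The proofs in \cite{acs22,y25,d26} choose later inputs in response to earlier messages. With several passes this is harder, because each choice must agree with everything computed in the previous passes. For colouring, Chechik, Chen and Zhang \cite{ccz26} recently pointed out that no lower bound against deterministic multi-pass algorithms has been established.

\paragraph{Deterministic \MIS{} Algorithms.}
Luby's algorithm \cite{l86} has been derandomised in several parallel models, see for example \cite{cdp20}. Each of its iterations removes a constant fraction of the edges. To finish in a constant number of passes we need polynomial progress in each step, as the random greedy algorithm achieves \cite{acgmw15}.

\subsection{Our Techniques}

\paragraph{The Lower Bound of \cite{akns24}.}
Their hard instance packs many smaller instances into a graph of Ruzsa--Szemer\'edi type \cite{rs78}. The final edges of the stream select a group of these instances, and force every \MIS{} to solve them. The forcing uses two copies of the graph joined by dense connections, an idea from \cite{ack19,cdk19}. The instances shrink so quickly that only $O(\log\log n)$ levels fit.

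\paragraph{Our Approach.}
We keep this outline, and combine it with an idea from \cite{d26}: use gadgets that resemble the \textsf{Equality} problem, and attack the one about which the algorithm knows least.

A gadget is a pair of vertex sets $X,Y$ held by two players. Its edges force part of any \MIS{} to lie in $Y\setminus X$. Each level holds $b$ gadgets, and the location of $Y\setminus X$ in the selected gadget determines which gadget of the next level is selected. A randomised algorithm can read all of these pointers at once by sampling. A deterministic one must spend nearly $n$ bits on each. So $b$ only has to exceed the memory \emph{per vertex}, up to lower-order factors, and $p$ levels fit on roughly $b^p$ vertices.

Our adversary keeps $X=Y$ in all levels that have not yet been reached, and commits to one level per pass. Since the selected gadgets are not known in advance, we cannot make the copies used for forcing identical. We instead make sure that every copy remains hard.

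\paragraph{The Algorithm.}
The randomised algorithm uses the fact that a small random set of vertices contains an independent set which leaves few edges undominated. To find such a set deterministically, we measure the quality of a vertex set by a ratio of two partition functions of the hard-core model (see \cite{dk25} for this model). We show that the set can be shrunk without increasing the ratio, and that the ratio barely changes when the graph is perturbed in cut norm. The latter is in the spirit of the continuity of free energies for dense graphs \cite{bclsv12}. A cut-norm summary can be computed deterministically in one pass, so each pass shrinks the set, until all of its edges fit in memory.

\subsection{Outline of this Work}
Section \ref{sec: prelims} collects the tools we need. Theorems \ref{thm: lower}, \ref{thm: upper} and \ref{thm: comm} are proved in Sections \ref{sec: lower}, \ref{sec: upper} and \ref{sec: comm} respectively.

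\section{Preliminaries}\label{sec: prelims}

We write $\log$ for the binary logarithm and $\ln$ for the natural one, and assume that $n$ is large. A \textbf{$q$-random subset} contains each element independently with probability $q$. The \textbf{density} of a subset of a finite set is the fraction of elements it contains. We use Hoeffding's inequality, and the Chernoff bound $\Pr(Z\le\bE Z/2)\le e^{-\bE Z/8}$ for binomial $Z$.

\subsection{Communication Complexity}

The edges of $G$ are partitioned among $t$ players. In each \textbf{round}, the players speak once each in a fixed order, by writing $s$ bits on a shared blackboard. A message depends only on the speaker's edges and on the blackboard. After the last round, the blackboard must determine an \MIS{} of $G$. The players can simulate a streaming algorithm by writing down its memory states, which gives the following.

\begin{fact}[cf.\ \cite{ams96}]\label{fact: simulation}
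For every $t$, a deterministic $p$-pass algorithm using $s$ bits yields a deterministic $t$-player, $p$-round protocol with $s$-bit messages.
\end{fact}

\subsection{The Cut Norm}

This subsection is needed only for the upper bounds. We identify a graph with its adjacency matrix. For a real matrix $F$, let $F[X,Y]$ be the submatrix on rows $X$ and columns $Y$, and let $F(X,Y)$ be the sum of its entries. The \textbf{cut norm} is $\cut F=\max_{X,Y}|F(X,Y)|$. It does not increase on passing to a submatrix, and
\[
\cut F\le\Vert F\Vert_{\infty\to1}\le4\cut F,
\qquad\text{where }\Vert F\Vert_{\infty\to1}=\max_{\Vert g\Vert_\infty\le1}\Vert Fg\Vert_1 .
\]

Let $\gamma_2(L)$ be the least value of $\max_u\Vert f_u\Vert_2\cdot\max_v\Vert g_v\Vert_2$ over all ways of writing $L_{uv}=\langle f_u,g_v\rangle$. This is a norm. By taking tensor products, it is submultiplicative under entrywise multiplication. Hence the entrywise exponential of $L$ has $\gamma_2$-norm at most $e^{\gamma_2(L)}$.

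\begin{fact}[Grothendieck's inequality, cf.\ \cite{an06}]\label{fact: groth}
For real matrices $F,L$ of the same shape, $|\sum_{u,v}F_{uv}L_{uv}|\le8\cut F\,\gamma_2(L)$.
\end{fact}

The next estimate is due to Rudelson and Vershynin \cite{rv07}. We include a proof of the form that we use.

\begin{proposition}\label{prop: submatrix}
Let $F$ be a symmetric matrix indexed by $V$, with zero diagonal and rows $F_v$. Put $\Sigma=\sum_v\Vert F_v\Vert_2$. For a $q$-random subset $Q\subseteq V$,
\[
\bE\cut{F[Q,V]}=O(q\cut F+q^{1/2}\Sigma),\qquad
\bE\cut{F[Q,Q]}=O(q^2\cut F+q^{3/2}\Sigma).
\]
\end{proposition}
\begin{proof}
For any matrix $L$ with rows $L_u$, we have $\Vert L[Q,\cdot]\Vert_{\infty\to1}=\max_g\sum_{u\in Q}|\langle L_u,g\rangle|$. By symmetrisation and the contraction principle \cite{lt91}, with independent random signs $\xi_u$,
\[
\bE\cut{L[Q,\cdot]}=O\Big(q\cut L+\bE\Big\Vert\sum_{u\in Q}\xi_uL_u\Big\Vert_1\Big)
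=O\Big(q\cut L+q^{1/2}\sum_v\Vert L[\cdot,v]\Vert_2\Big).
\]
This gives the first bound. For the second, let $X\subseteq V$ be uniformly random. As the diagonal vanishes, $F[Q,Q]$ is four times the average over $X$ of $F[Q\cap X,Q\setminus X]$, padded with zeros. For fixed $X$ the sets $Q\cap X$ and $Q\setminus X$ are independent, so we may apply the displayed bound to the rows and then to the columns.
\end{proof}

\section{Theorem \ref{thm: lower}: The Lower Bound}\label{sec: lower}

\subsection{Step One: A Single Level}

\subsubsection{Packing Induced Blocks}

We need a version of the construction of Behrend \cite{b46} and of Ruzsa and Szemer\'edi \cite{rs78}.

\begin{lemma}\label{lem: packing}
Let $r,m\ge2$ be integers and put $\rho=1/(300r^2m^2)$. There are a set $\Gamma$ of $5((r+4)m)^r$ points, a set $\cA$ of $b\ge m^{r-2}/r$ labels, and families $\cB_a$ $(a\in\cA)$ of $5$-element subsets of $\Gamma$, called blocks, with these properties.
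\begin{itemize}
\item Each $\cB_a$ consists of at least $\rho|\Gamma|$ pairwise disjoint blocks. We write $W_a$ for their union.
\item If $a'\ne a$, then every block of $\cB_{a'}$ has at most one point in $W_a$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\Gamma=\{0,\dots,4\}\times[(r+4)m]^r$. Vectors in $[m]^r$ have at most $rm^2$ different lengths, so some set $\cA$ of at least $m^{r-2}/r$ of them has a common length. For $a\in\cA$, let $c_a$ be a most frequent value of $\langle a,x\rangle$ over $x\in[rm]^r$. Let $\cB_a$ consist of the blocks
\[
\{(i,x+ia):0\le i\le4\}\qquad\text{for }x\in[rm]^r\text{ with }\langle a,x\rangle=c_a .
\]
These are disjoint, and there are at least $(rm)^r/(r^2m^2)\ge|\Gamma|/(5e^4r^2m^2)\ge\rho|\Gamma|$ of them.

Every $(i,z)\in W_a$ satisfies $\langle a,z\rangle=c_a+i\Vert a\Vert^2$. If two points of a block of $\cB_{a'}$ satisfy this equation, subtracting gives $\langle a,a'\rangle=\Vert a\Vert^2=\Vert a'\Vert^2$. Hence $a=a'$.
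\end{proof}

In particular, two distinct points lie together in at most one block, and each block has only one label. We split the ten pairs inside each block into a \textbf{red} $5$-cycle and a \textbf{blue} $5$-cycle.

\subsubsection{The Compression Step}

A player's input will be a tuple $X=(X^a)_{a\in\cA}$ of subsets of $V$. For a family $\cX\subseteq(2^V)^{\cA}$, write $\cX^a=\{X^a:X\in\cX\}\subseteq 2^V$ for its projection onto the label $a$.

\begin{lemma}\label{lem: projection}
If $\cX$ has density at least $2^{-k}$, then some $\cX^a$ has density at least $2^{-k/b}$.
\end{lemma}
\begin{proof}
Since $\cX\subseteq\prod_a\cX^a$, the product of the $b$ densities is at least $2^{-k}$.
\end{proof}

A dense projection contains two sets whose difference lies wherever we choose, and looks random there.

\begin{lemma}\label{lem: difference}
Let $\cP\subseteq2^V$ have density $\alpha$, let $U\subseteq V$, and let $\cE\subseteq2^U$. Suppose that a $\frac14$-random subset of $U$ belongs to $\cE$ with probability less than $\alpha^2$. Then there are $X,Y\in\cP$ with $Y\setminus X\subseteq U$ and $Y\setminus X\notin\cE$.
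\end{lemma}
\begin{proof}
Choose $X\subseteq V$ uniformly, and obtain $Y$ from $X$ by resampling the membership of each vertex of $U$. Given $X\setminus U$, the two sets are independent and identically distributed. Therefore
\[
\Pr(X,Y\in\cP)=\bE\big[\Pr(X\in\cP\mid X\setminus U)^2\big]\ge\alpha^2 .
\]
On the other hand, $Y\setminus X$ is a $\frac14$-random subset of $U$, so $\Pr(Y\setminus X\in\cE)<\alpha^2$.
\end{proof}

\subsection{Step Two: Combining Multiple Levels}

\subsubsection{The Hard Communication Game}

Fix integers $p,g\ge1$ and a packing from Lemma \ref{lem: packing}. Define
\[
\eta=\frac{\rho^p}{10p},\qquad T=8^p\lceil10/\eta\rceil,\qquad T_j=T/8^j,\qquad M=5g|\Gamma|^p .
\]
Note that $T_j\ge10/\eta$ for $0\le j\le p$. There are $p+1$ levels. Each level $j\in\{1,\dots,p\}$ uses the points $\Gamma$ and the labels $\cA_j=\cA$. Level $0$ uses a set $\Gamma_0$ made of $g$ disjoint blocks, also coloured red and blue. These all have the same label $a_0$, so $\cA_0=\{a_0\}$ and $W_{a_0}=\Gamma_0$.

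\begin{tcolorbox}[standard jigsaw,opacityback=0,breakable]
\textbf{\underline{The Multi-Level \MIS{} Game}}

\medskip
\textbf{Vertices:} $V=\Gamma_0\times\Gamma^p\times[T]$. The first $p+1$ coordinates of a vertex $v$ are written $v_0,\dots,v_p$.

\medskip
\textbf{Inputs:} Level $j$ has two players. Alice$_j$ holds $X_j\in(2^V)^{\cA_j}$ and Bob$_j$ holds $Y_j\in(2^V)^{\cA_j}$.

\medskip
\textbf{Edges:} Suppose that $u_i=v_i$ for all $i<j$, and that $u_j\neq v_j$ lie in a common block with label $a$.
\begin{enumerate}
\item Alice$_j$ has the edge $uv$ if the pair $u_jv_j$ is red and $u,v\in X_j^a$.
\item Bob$_j$ has the edge $uv$ if the pair $u_jv_j$ is blue and $u,v\notin Y_j^a$.
\end{enumerate}
There are no other edges.

\medskip
\textbf{Speaking order:} Alice$_p$, Bob$_p$, Alice$_{p-1}$, Bob$_{p-1}$, \dots, Alice$_0$, Bob$_0$.
\end{tcolorbox}

A pair of vertices determines its level, label and colour, so it can be an edge of at most one player. Thus $G$ is simple for every choice of inputs. No edge joins two different blocks of $\Gamma_0$, so every component has at most $5|\Gamma|^pT$ vertices.

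For a prefix $\sigma=(\sigma_0,\dots,\sigma_{j-1})$, let $V_\sigma$ be the set of vertices that begin with $\sigma$. A prefix of length $p+1$ is a \textbf{cell}. There are $M$ cells, and the $T$ vertices of a cell span no edges.

\subsubsection{Understanding the Maximal Independent Sets}

Given labels $a_0,\dots,a_p$, put
\[
R_0=V,\qquad R_{j+1}=Y_j^{a_j}\setminus X_j^{a_j}\quad(0\le j\le p).
\]
A \textbf{box} is a set of cells of the form $B_0\times\dots\times B_p$ with each $B_j\in\cB_{a_j}$. Boxes are pairwise disjoint, and there are at least $g(\rho|\Gamma|)^p=2p\eta M$ of them.

\begin{lemma}\label{lem: forcing}
Suppose that $R_{j+1}\subseteq R_j\subseteq\{v:v_j\in W_{a_j}\}$ for all $0\le j\le p$. Let $I$ be any \MIS{} of $G$. Then every box contains a cell $\sigma$ with $I\cap V_\sigma=R_{p+1}\cap V_\sigma$.
\end{lemma}
\begin{proof}
Fix a box $B_0\times\dots\times B_p$. Call a prefix $\sigma$ of length $j$ \emph{clean} if $I\cap V_\sigma$ is contained in $R_j$ and is an \MIS{} of $G[R_j\cap V_\sigma]$. The empty prefix is clean. A clean cell satisfies the conclusion, since it spans no edges. So it suffices to extend a clean prefix $\sigma$ of length $j\le p$ to a clean prefix $\sigma z$ with $z\in B_j$.

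Write $X=X_j^{a_j}$ and $Y=Y_j^{a_j}$. Consider the points $z\in B_j$ for which $I\cap V_{\sigma z}$ meets $X$. No two of them form a red pair, as otherwise $I$ would span an edge of Alice$_j$. They are thus independent in a $5$-cycle, and there are at most two of them. Using the blue cycle in the same way, there are at most two points $z\in B_j$ for which $I\cap V_{\sigma z}$ meets $V\setminus Y$. Since $|B_j|=5$, some $z\in B_j$ satisfies
\[
I\cap V_{\sigma z}\subseteq Y\setminus X=R_{j+1}.
\]

It remains to check maximality. Let $v\in(R_{j+1}\cap V_{\sigma z})\setminus I$. As $\sigma$ is clean and $v\in R_j$, the vertex $v$ has a neighbour $u\in I\cap V_\sigma\subseteq R_j$. Suppose that $u_j\ne z$. Then $uv$ is an edge of level $j$. Both $u_j$ and $v_j$ lie in $W_{a_j}$, so the block containing them has label $a_j$ (by Lemma \ref{lem: packing} if $j\ge1$, and trivially if $j=0$). The edge therefore requires $v\in X$ or $v\notin Y$, contrary to $v\in R_{j+1}$. Hence $u\in I\cap V_{\sigma z}$, and $\sigma z$ is clean.
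\end{proof}

\subsubsection{The Adversary}

\begin{lemma}\label{lem: adversary}
A deterministic $p$-round protocol that finds an \MIS{} for all inputs of the game has message length $s\ge bM/(4p)$.
\end{lemma}
\begin{proof}
Suppose that $s<bM/(4p)$. After round $j$, where $0\le j\le p$, we will have fixed the blackboard so far, the labels $a_0,\dots,a_j$, and the inputs of all levels $i<j$. These determine $R_0,\dots,R_j$. For each remaining level $i\ge j$ we keep a family $\cX_i\subseteq(2^V)^{\cA_i}$. We maintain four properties.
\begin{enumerate}
\item[(a)] Every choice of $X_i,Y_i\in\cX_i$ for $i\ge j$ produces the fixed blackboard in rounds $1,\dots,j$.
\item[(b)] Each $\cX_i$ has density at least $2^{-2js}$, and the projection $\cX_j^{a_j}$ has density more than $2^{-M/2}$.
\item[(c)] $R_0\supseteq\dots\supseteq R_j$, and $R_i\subseteq\{v:v_i\in W_{a_i}\}$ for all $i\le j$.
\item[(d)] Among the cells $\sigma$ with $\sigma_i\in W_{a_i}$ for all $i\le j$, at most $j\eta M$ have $|R_j\cap V_\sigma|<T_j$.
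\end{enumerate}
For $j=0$, these hold when each $\cX_i$ contains all tuples. Suppose that they hold for some $j<p$. We construct round $j+1$ in three steps.

\medskip\noindent\emph{Fixing the messages of levels $p,\dots,j+1$.}
We treat these levels in speaking order. When level $i$ is reached, the blackboard is fixed. Each $Z\in\cX_i$ determines the two messages that Alice$_i$ and Bob$_i$ write when $X_i=Y_i=Z$. Replace $\cX_i$ by a largest subfamily on which these two messages are constant. This loses a factor of at most $2^{2s}$ in density.

Now take any $X_i,Y_i$ in the new family, not necessarily equal. Alice$_i$ writes the chosen first message, because she does so on the input $(X_i,X_i)$. Bob$_i$ then has the same view as on the input $(Y_i,Y_i)$, so he writes the chosen second message.

\medskip\noindent\emph{Choosing the next label.}
By Lemma \ref{lem: projection}, there is a label $a_{j+1}$ for which $\cX_{j+1}^{a_{j+1}}$ has density at least $2^{-2ps/b}>2^{-M/2}$. This establishes (b).

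\medskip\noindent\emph{Fixing the inputs of level $j$.}
Let $U=\{v\in R_j:v_{j+1}\in W_{a_{j+1}}\}$. Say that $R\subseteq U$ \emph{depletes} a cell $\sigma$ if $|U\cap V_\sigma|\ge T_j$ but $|R\cap V_\sigma|<T_{j+1}$. By the Chernoff bound, a $\frac14$-random subset of $U$ depletes a given cell with probability at most
\[
e^{-T_j/32}=e^{-T_{j+1}/4}\le e^{-2.5/\eta},
\]
and different cells are independent. A union bound over sets of cells shows that it depletes at least $\eta M$ cells with probability at most $2^Me^{-2.5M}\le2^{-M}$.

Apply Lemma \ref{lem: difference} to $\cP=\cX_j^{a_j}$, and extend the two resulting sets to tuples in $\cX_j$. We obtain $X_j,Y_j\in\cX_j$ such that $R_{j+1}$ is contained in $U$ and depletes fewer than $\eta M$ cells. Fix these inputs. Then (c) holds. So does (d), because $U\cap V_\sigma=R_j\cap V_\sigma$ whenever $\sigma_{j+1}\in W_{a_{j+1}}$.

The players of level $j$ have not yet spoken in this round, so by (a) our choice is consistent with the blackboard. All players who have still to speak now have fixed inputs. Their messages are determined, which establishes (a) for round $j+1$.

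\medskip\noindent\emph{The contradiction.}
After round $p$ the output $I$ is fixed, while $X_p,Y_p\in\cX_p$ may still be chosen freely. Call a cell \emph{rich} if $|R_p\cap V_\sigma|\ge T_p$. By (d), at least $2p\eta M-p\eta M\ge\eta M$ boxes consist entirely of rich cells.

Let $R$ be a $\frac14$-random subset of $R_p$. A rich cell satisfies $R\cap V_\sigma=I\cap V_\sigma$ with probability at most $(3/4)^{10/\eta}$, independently of the other cells. So the probability that at least $\eta M$ rich cells do so is at most $2^M(3/4)^{10M}\le2^{-M}$.

By Lemma \ref{lem: difference} with $U=R_p$, there are $X_p,Y_p\in\cX_p$ such that $R_{p+1}\subseteq R_p$ and fewer than $\eta M$ rich cells satisfy $R_{p+1}\cap V_\sigma=I\cap V_\sigma$. The protocol outputs $I$ on this input, so $I$ is an \MIS. By Lemma \ref{lem: forcing}, each of the boxes above contains such a rich cell. This is a contradiction.
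\end{proof}

\subsubsection{Bringing it all Together}

\LOWER*
\begin{proof}
Put $\ell=\log\Delta$, $\zeta=\sqrt{\ell\log\ell}$ and $r=\lceil\sqrt{\ell/\log\ell}\,\rceil$. Then $p\le cr$, $\ell/r\le\zeta$ and $r\log r=O(\zeta)$. Regard the bound $\Lambda(m)=5|\Gamma|^pT$ on the component size as a function of $m$. Since $\log T=O(p\log(rm))$,
\begin{equation}\label{eq: size}
pr\log m\le\log\Lambda(m)\le pr\log m+O(pr\log r+p\log m).
\end{equation}
In particular $\log\Lambda(2)=O(c\ell)$, so $\Lambda(2)\le\Delta$ if $c$ is small enough. Let $m\ge2$ be the largest integer with $\Lambda(m)\le\Delta$.

The first inequality in \eqref{eq: size} gives $p\log m\le\ell/r\le\zeta$, and hence $\log T=O(\zeta)$. The second, applied to $m+1\le2m$, gives $\ell\le pr\log m+O(p\zeta)$. Therefore
\[
\log b\ge r\log m-2\log m-\log r\ge\ell/p-O(\zeta).
\]
Take $g=\lfloor n/\Lambda(m)\rfloor$, so that $n/2\le MT\le n$, and add isolated vertices to reach exactly $n$. Every input has maximum degree at most $\Delta$. By Fact \ref{fact: simulation} and Lemma \ref{lem: adversary}, the algorithm uses at least
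\[
\frac{bM}{4p}\ge\frac{bn}{8pT}\ge n\cdot\Delta^{1/p}\cdot2^{-O(\zeta)}
\]
bits. Finally, let $\Delta=n$, and let $p$ be at most a sufficiently small constant times $\sqrt{\log n/\log\log n}$. Then this bound is at least $n2^{\zeta}$, which exceeds $n\cdot\mathrm{polylog}(n)$.
\end{proof}

\begin{remark}
The bound with $\Delta=n$ also holds for finding a maximal clique. Each pair of vertices is reserved for at most one player. Reserve the remaining pairs for Bob$_0$, and let each player complement their edges within their reserved pairs.
\end{remark}

\section{Theorem \ref{thm: upper}: The Algorithm}\label{sec: upper}

For an independent set $I$, let $\Res(I)$ be the set of vertices that are neither in $I$ nor adjacent to it. The algorithm repeatedly calls the following deterministic substitute for the residual sparsity property of \cite{acgmw15}.

\begin{lemma}\label{lem: phase}
Let $K$ be an integer with $\log^5n\le K\le D\le n$. Let $G$ be the subgraph of the input induced by a known set of at most $N\le n$ vertices, and suppose that it has maximum degree at most $D$. Using $O(\log n/\log K)$ passes and $O(NK^{13})$ bits, one can deterministically find an independent set $I$ of $G$ such that $G[\Res(I)]$ has $O(ND/K)$ edges.
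\end{lemma}

While proving this lemma we write $V$ for the vertex set of this subgraph, and put
\[
\tau=\frac{N}{DK},\qquad\varepsilon=K^{-6}.
\]

\subsection{Step One: A Potential for Vertex Sets}

Call a matrix $A\in[0,1]^{V\times V}$ \textbf{admissible} if it is symmetric, has zero diagonal, and has row sums at most $6D$. For $I\subseteq V$ define
\[
\omega(I)=\prod_{\{u,v\}\subseteq I}(1-A_{uv}),\quad
r_x(I)=\prod_{u\in I}(1-A_{ux}),\quad
c(I)=\frac1{72D^2}\sum_{x,y\in V}A_{xy}\,r_x(I)\,r_y(I).
\]
When $A$ is a graph, $\omega$ is the indicator of independent sets, and for such a set $36D^2c(I)$ is the number of edges inside $\Res(I)$. For $S\subseteq V$, $\lambda>0$ and $\theta\in\{0,1\}$, let
\[
Z_\theta(A,S,\lambda)=\sum_{I\subseteq S}\lambda^{|I|}\omega(I)e^{-\theta c(I)},\qquad
\Phi(A,S,\lambda)=\ln\frac{Z_0(A,S,\lambda)}{Z_1(A,S,\lambda)}.
\]
Thus $\Phi=-\ln\bE e^{-c(I)}$, where $I\subseteq S$ is drawn with probability proportional to $\lambda^{|I|}\omega(I)$. Together with Jensen's inequality this gives
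\begin{equation}\label{eq: sandwich}
0\le\min_{I\subseteq S,\ \omega(I)>0}c(I)\le\Phi(A,S,\lambda)\le\bE\,c(I).
\end{equation}

We record how $c$ changes when vertices are added to a set $J$. For functions on $V\times V$, define the positive semidefinite form
\[
\langle f,f'\rangle_J=\frac1{72D^2}\sum_{x,y}A_{xy}\,r_x(J)\,r_y(J)\,f(x,y)f'(x,y).
\]
Let $\psi_u(x,y)=1-(1-A_{ux})(1-A_{uy})$ and $d_u=\langle1,\psi_u\rangle_J$. For distinct $u,v\notin J$,
\begin{equation}\label{eq: increments}
c(J)-c(J+u)=d_u,\qquad c(J)-c(J+u+v)=d_u+d_v-\langle\psi_u,\psi_v\rangle_J .
\end{equation}
Since $0\le\psi_u(x,y)\le\min\{1,A_{ux}+A_{uy}\}$ and the row sums are at most $6D$,
\begin{equation}\label{eq: bounded}
0\le\langle\psi_u,\psi_u\rangle_J\le d_u\le1 .
\end{equation}

The potential has three useful properties. First, it is small at the start.

\begin{lemma}\label{lem: start}
If $A$ is a graph on $V$ of maximum degree at most $D$, then $\Phi(A,V,K/D)\le\tau$.
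\end{lemma}
\begin{proof}
Let $\lambda=K/D$ and fix a vertex $x$. Consider the pairs $(I,y)$ in which $I$ is independent, $xy$ is an edge, and $r_x(I)=r_y(I)=1$. Then $y\notin I$, the set $I+y$ is independent, and $y$ is the only neighbour of $x$ in $I+y$. So the map $(I,y)\mapsto I+y$ is injective, and it multiplies the weight $\lambda^{|I|}$ by $\lambda$. Hence
\[
\lambda\cdot\bE\sum_yA_{xy}\,r_x(I)\,r_y(I)\le1 .
\]
Summing over $x$ gives $\bE\,c(I)\le N/(72\lambda D^2)\le\tau$. Now apply \eqref{eq: sandwich}.
\end{proof}

Second, the set $S$ can be shrunk if $\lambda$ is raised in proportion.

\begin{lemma}\label{lem: shrink}
Let $A$ be admissible, $S\subseteq V$, $\lambda>0$ and $0<q<1$, with $q+3\lambda\le1$. There is a random set $S'\subseteq S$, stochastically dominated by a $(q+3\lambda)$-random subset of $S$, such that
\[
\bE\,\Phi(A,S',\lambda/q)\le\Phi(A,S,\lambda).
\]
\end{lemma}
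\begin{proof}
Draw $I\subseteq S$ with probability proportional to $\lambda^{|I|}\omega(I)e^{-c(I)}$. Let $S'=I\cup Q$, where $Q$ is an independent $q$-random subset of $S$. By \eqref{eq: increments} and \eqref{eq: bounded}, adding a vertex to $I$ multiplies its weight by at most $e\lambda$. So each vertex lies in $I$ with probability at most $3\lambda$, whatever the status of the other vertices. This proves the domination.

For every $U\subseteq S$,
\[
\Pr(S'=U)=\sum_{J\subseteq U}\Pr(I=J)\,q^{|U|-|J|}(1-q)^{|S|-|U|}
=\Pr(Q=U)\cdot\frac{Z_1(A,U,\lambda/q)}{Z_1(A,S,\lambda)}.
\]
Consequently
\[
\bE\,e^{\Phi(A,S',\lambda/q)}=\frac{\bE\,Z_0(A,Q,\lambda/q)}{Z_1(A,S,\lambda)}=\frac{Z_0(A,S,\lambda)}{Z_1(A,S,\lambda)},
\]
and Jensen's inequality finishes the proof.
\end{proof}

Third, the potential is Lipschitz in the cut norm.

\begin{lemma}\label{lem: stable}
Let $A^0,A^1$ be admissible and let $F=A^1-A^0$. Then
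\[
|\Phi(A^1,S,\lambda)-\Phi(A^0,S,\lambda)|
=O\Big(\lambda^2\cut{F[S,S]}+\frac\lambda D\cut{F[S,V]}+\frac1{D^2}\cut F\Big).
\]
\end{lemma}
\begin{proof}
Fix $\theta\in\{0,1\}$. Evaluate all quantities at the admissible matrix $A=A^0+tF$, where $0\le t\le1$, and write a dot for the derivative in $t$. It suffices to bound $|\dot Z_\theta|/Z_\theta$ by the stated expression. By the product rule,
\begin{align*}
\dot\omega(I)&=-\sum_{\{u,v\}\subseteq I}F_{uv}\,\omega(I-u-v)\,r_u(I-u-v)\,r_v(I-u-v),\\
72D^2\,\dot c(I)&=\sum_{x,y}F_{xy}\,r_x(I)\,r_y(I)-2\sum_{u\in I}\sum_{x,y}F_{ux}\,r_x(I-u)\,A_{xy}\,r_y(I).
\end{align*}
Let $w(J)=\lambda^{|J|}\omega(J)e^{-\theta c(J)}$. Substitute the above into $\dot Z_\theta$, and index the three sums by $J=I-u-v$, $J=I$ and $J=I-u$ respectively. Using \eqref{eq: increments}, we obtain
\[
\dot Z_\theta=\sum_{J\subseteq S}w(J)\Big(-\frac{\lambda^2}2\,\Sigma_1(J)-\frac\theta{72D^2}\,\Sigma_2(J)+\frac{\theta\lambda}{36D^2}\,\Sigma_3(J)\Big),
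\]
where, abbreviating $r_x(J)$ to $r_x$,
\begin{align*}
\Sigma_1(J)&=\sum_{u,v\in S\setminus J}F_{uv}\cdot r_ur_v\cdot\exp\big(\theta(d_u+d_v-\langle\psi_u,\psi_v\rangle_J)\big),\\
\Sigma_2(J)&=\sum_{x,y\in V}F_{xy}\cdot r_xr_y,\\
\Sigma_3(J)&=\sum_{u\in S\setminus J}\ \sum_{x\in V}F_{ux}\cdot r_ue^{\theta d_u}r_x\cdot\Big(\sum_yA_{xy}r_y-\sum_yA_{uy}A_{xy}r_y\Big).
\end{align*}
The terms with $u=v$ may be included in $\Sigma_1$ because $F_{uu}=0$.

We bound each sum by Fact \ref{fact: groth}. By \eqref{eq: bounded}, the exponent in $\Sigma_1$ has $\gamma_2$-norm at most $3$ as a matrix in $(u,v)$. So the matrix multiplying $F$ has $\gamma_2$-norm at most $e^3$, and $|\Sigma_1|=O(\cut{F[S,S]})$. Likewise $|\Sigma_2|=O(\cut F)$.

In the bracket in $\Sigma_3$, the first term depends only on $x$ and is at most $6D$. The second is the inner product of $(A_{uy})_y$ and $(A_{xy}r_y)_y$, each of squared length at most $6D$. So the bracket has $\gamma_2$-norm at most $12D$, and $|\Sigma_3|=O(D\cut{F[S,V]})$.

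These bounds are uniform in $J$. Since $w\ge0$ and $\sum_Jw(J)=Z_\theta$, the lemma follows.
\end{proof}

\subsection{Step Two: Summarising the Stream}

A reweighted sample of the edges approximates $G$ in cut norm, but it is not admissible, as its entries exceed $1$. We therefore convert it into a matrix with bounded entries and a short description. The proof combines merge-and-reduce \cite{bceg07} with a weak regularity argument \cite{fk99,ttv09}.

\begin{lemma}\label{lem: summary}
Let $P$ be a set of pairs of distinct vertices of $V$ in which membership can be tested, and let $G'$ consist of the $m$ edges of $G$ that lie in $P$. In one pass and $O(N\varepsilon^{-2}\log^4n)$ bits, one can deterministically compute a description of a symmetric matrix $H\in[0,1]^{V\times V}$ that is supported on $P$, has row sums at most $2D$, and satisfies $\cut{H-G'}=O(\varepsilon m)$. Entries of $H$ can be evaluated in the same space.
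\end{lemma}
\begin{proof}
If $m=0$ we return $H=0$, so assume that $m\ge1$.

\medskip\noindent\emph{The pass.}
Let $k=\lceil N\varepsilon^{-2}\log^2n\rceil$. Any $2k$ edges contain $k$ edges which, when doubled, are within $O(\sqrt{kN})$ of them in cut norm. To see this, pair up the edges, keep a random one from each pair, and apply Hoeffding's inequality with a union bound over the at most $4^N$ pairs $(X,Y)$. Such a subset can be found by exhaustive search.

Keep $O(\log n)$ buffers, where edges in buffer $i$ have weight $2^i$ and new edges enter buffer $0$. Whenever buffer $i$ holds $2k$ edges, move such a subset to buffer $i+1$ and discard the rest. This happens at most $m/(2^{i+1}k)$ times, each with error $O(2^i\sqrt{kN})$. So the final weighted graph $B$ satisfies $\cut{B-G'}=O(m\sqrt{N/k}\log n)=O(\varepsilon m)$. It occupies $O(k\log^2n)$ bits.

\medskip\noindent\emph{A short description exists.}
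Regard $P$ as a symmetric set of ordered pairs. For $\Theta\in\mathbb R^P$, let $L_{uv}=e^{\Theta_{uv}}/(1+e^{\Theta_{uv}})$ on $P$, and let $L$ vanish elsewhere. Consider the non-negative loss
\[
\sum_{(u,v)\in P}\big(\ln(1+e^{\Theta_{uv}})-G'_{uv}\Theta_{uv}\big).
\]
Start with all $\Theta_{uv}=-2\ln n$, where the loss is $O(m\log n)$. Suppose that some $X,Y$ satisfy $d=|L(X,Y)-G'(X,Y)|>\varepsilon m$. Shift $\Theta$ on $X\times Y$ by $\kappa=\ln(1+\varepsilon/8)$, in the direction that reduces this discrepancy. The derivative of the loss in $\Theta_{uv}$ is $L_{uv}-G'_{uv}$. The second derivative is at most $L_{uv}$, which at most doubles during the shift. So the loss changes by at most
\[
-\kappa d+\kappa^2L(X,Y)\le-\kappa d+\kappa^2(2m+d)\le-\kappa d/2=-\Omega(\varepsilon^2m).
\]
After $O(\varepsilon^{-2}\log n)$ shifts, therefore, $\cut{L-G'}\le\varepsilon m$.

Replace $L$ by its average with its transpose, and round the entries down to multiples of $\varepsilon/n^2$. Then $\cut{L-G'}\le2\varepsilon m$. Let $X$ be the set of rows with sum more than $2D$. We have
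\[
L(X,V)\le D|X|+2\varepsilon m\le L(X,V)/2+2\varepsilon m,
\]
so $L(X,V)\le4\varepsilon m$. Setting these rows and columns to zero gives a matrix $H$ with all the required properties.

\medskip\noindent\emph{Finding it.}
This $H$ is determined by the list of shifts, which takes $O(N\varepsilon^{-2}\log n)$ bits. Moreover, every list yields in this way a symmetric matrix with entries in $[0,1]$, support in $P$, and row sums at most $2D$. The algorithm tries all lists of at most this length, and keeps one whose matrix is closest to $B$ in cut norm.
\end{proof}

\subsection{Bringing it all Together}

\begin{proof}[Proof of Lemma \ref{lem: phase}]
We add two terms to the potential, to control the size of $S$ and the number of edges inside it:
\[
\Psi(A,S,\lambda)=\Phi(A,S,\lambda)+\frac{\lambda|S|}{K^2}+\frac{\lambda^2A(S,S)}{K^3}.
\]
Let $\lambda_i=K^{i+1}/D$, and let $h\le\log n/\log K$ be the largest index with $\lambda_h\le1$. We construct sets $V=S_0\supseteq\dots\supseteq S_h$, one per pass. Write $\Psi_i=\Psi(G,S_i,\lambda_i)$. By Lemma \ref{lem: start}, $\Psi_0\le3\tau$.

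Given $S=S_i$ with $i<h$, divide the pairs of vertices into three classes according to their number of endpoints in $S$. Apply Lemma \ref{lem: summary} to the three classes in the same pass, and let $H$ be the sum of the results. Then $H$ is admissible, and $F=H-G$ satisfies
\[
\cut{F[S,S]}=O(\varepsilon G(S,S)),\qquad\cut{F[S,V]}=O(\varepsilon|S|D),\qquad\cut F=O(\varepsilon ND).
\]
By Lemma \ref{lem: stable}, for all $S'\subseteq S$ and $\lambda'\le K\lambda_i$,
\begin{equation}\label{eq: transfer}
|\Psi(H,S',\lambda')-\Psi(G,S',\lambda')|
=O(\varepsilon)\Big(K^2\lambda_i^2G(S,S)+K\lambda_i|S|+\frac ND\Big)
=O\Big(\frac{\Psi_i+\tau}K\Big).
\end{equation}
Lemma \ref{lem: shrink} with $q=1/K$ shows that some $S'\subseteq S$ has
\[
\Psi(H,S',\lambda_{i+1})\le(1+3\lambda_{i+1})^2\,\Psi(H,S,\lambda_i).
\]
The algorithm lets $S_{i+1}$ be a subset of $S$ that minimises the left side to within $\tau/K$. This search fits in the space bound: each $Z_\theta$ is a sum of at most $2^N$ non-negative terms, which need only be computed to relative accuracy $1/\mathrm{poly}(n)$. Using \eqref{eq: transfer} twice,
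\[
\Psi_{i+1}+\tau\le(1+3\lambda_{i+1})^2\,(1+O(1/K))\,(\Psi_i+\tau).
\]
Since $\sum_{i\le h}\lambda_i\le2$ and $h\le K$, we conclude that $\Psi_h=O(\tau)$.

As $\lambda_h>1/K$, it follows that $|S_h|=O(K^3\tau)=O(NK^2/D)$. In one more pass we store all $O(NK^2)$ edges incident to $S_h$, and compute a matrix $H$ with $\cut{H-G}=O(\varepsilon ND)$. We now know every independent set $I\subseteq S_h$, together with $\Res(I)$. By \eqref{eq: sandwich}, one of them leaves at most $36D^2\Psi_h=O(ND/K)$ edges. We return one that minimises $H(\Res(I),\Res(I))$, which leaves at most $O(\varepsilon ND)$ further edges. The space used is $O(NK^{12}\log^4n)=O(NK^{13})$.
\end{proof}

\UPPER*
\begin{proof}
We maintain an independent set, and the set $U$ of vertices that are neither in it nor adjacent to it. While $U\ne\emptyset$, we run the following \emph{epoch}, with $N=|U|$ and $K=\lfloor(n^{1+\delta}/N)^{1/13}\rfloor$ fixed at its start. Note that $\log^5n\le K\le n$.
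\begin{enumerate}
\item Set $U'=U$ and $D=n$.
\item While $D>K$:
\begin{enumerate}
\item Apply Lemma \ref{lem: phase} to $G[U']$, and add the resulting set to the solution. In one pass, delete this set and its neighbours from both $U$ and $U'$.
\item In one pass, compute all degrees in $G[U']$. \emph{Postpone} the vertices of degree more than $D/\sqrt K$, by deleting them from $U'$ only. Replace $D$ by $D/\sqrt K$.
\end{enumerate}
\item Store $G[U']$, add an \MIS{} of it to the solution, and update $U$ in one more pass.
\end{enumerate}
The graph $G[U']$ always has maximum degree at most $D$, and the solution stays independent. When $U=\emptyset$ it is maximal. The space used is $O(NK^{13}+n\log n)=O(n^{1+\delta})$.

An epoch has $O(\log n/\log K)$ iterations, so it takes $O((\log n/\log K)^2)$ passes. By Lemma \ref{lem: phase}, each iteration postpones $O(N/\sqrt K)$ vertices. Only postponed vertices can remain in $U$ after the epoch, and there are $O(N\log n/\sqrt K)\le N/K^{1/4}$ of them. Hence $\log(n^{1+\delta}/N)$, which is $\Theta(\log K)$ and starts at $\delta\log n$, grows by a factor of at least $1+1/60$ per epoch. The numbers of passes are thus bounded by a geometric series with sum $O(1/\delta^2)$.
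\end{proof}

\section{Theorem \ref{thm: comm}: The Extension to Protocols}\label{sec: comm}

Players can examine their own edges for free. This lets them shrink the vertex set in a single step.

\COMM*
\begin{proof}
We show how to meet the guarantee of Lemma \ref{lem: phase} in $O(1)$ rounds, with messages of $O(NK^{13}+n\log n)$ bits. The other steps of an epoch are simulated using Fact \ref{fact: simulation}. Each epoch then takes $O(\log n/\log K)$ rounds, and the geometric series sums to $O(1/\delta)$.

We keep the notation $V,\tau,\varepsilon$ of Section \ref{sec: upper}. If $D\le2K^8$, the players write down all edges of $G$. Otherwise, put
\[
\lambda=K/D,\qquad q=K^8/D,\qquad\lambda'=\lambda/q .
\]
Player $i$ writes the summary from Lemma \ref{lem: summary} of their own part $G_i$ of $G$, read in lexicographic order. All players then take the first tuple of edge-disjoint graphs $H_1,\dots,H_t$ that would produce the same summaries and whose union $H$ has maximum degree at most $D$. Such a tuple exists, since $(G_1,\dots,G_t)$ is one. Player $i$ knows $F_i=G_i-H_i$. Each row of $F_i$ has Euclidean length at most $\sqrt{2D}$, and $\sum_i\cut{F_i}=O(\varepsilon ND)$.

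For $S\subseteq V$, define
\[
f(S)=\Phi(H,S,\lambda')+\frac{\lambda'|S|}{K^2}
+\sum_{i=1}^t\Big((\lambda')^2\cut{F_i[S,S]}+\frac{\lambda'}D\cut{F_i[S,V]}\Big).
\]
Draw $S$ by applying Lemma \ref{lem: shrink} to $H$, $V$, $\lambda$ and $q$. Its distribution is known to all players, and is dominated by that of a $2q$-random set. By Lemmas \ref{lem: start} and \ref{lem: shrink}, the first two terms of $f$ have expectation $O(\tau)$. By Proposition \ref{prop: submatrix} and $t\le K$, the sum has expectation
\[
O\Big((\lambda^2ND+\lambda N)\Big(\varepsilon+\frac t{\sqrt{qD}}\Big)\Big)=O(K^3\tau\cdot K^{-3})=O(\tau).
\]

We remove the randomness as in Newman's theorem \cite{n91}. We have $0\le f\le\mathrm{poly}(n)$ and $\tau\ge n^{-2}$, and there are at most $(t+1)^{n^2}$ inputs. By Hoeffding's inequality and a union bound, there is a list of $n^{O(1)}$ sets over which $f$ has average $O(\tau)$, simultaneously for all inputs consistent with the blackboard. The players agree on such a list without communication. We may assume that its length is a power of $n$.

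The first two terms of $f$ are public, and each remaining term is known to one player. The players split the list into $n$ equal parts. In one round, each writes the average of their terms over every part to within $\tau/t$, using $O(n\log n)$ bits. They then recurse on the part with the smallest estimated average of $f$. After $O(1)$ rounds they have a single set $S$ with $f(S)=O(\tau)$.

Lemma \ref{lem: stable} now gives $\Phi(G,S,\lambda')=O(f(S)+\varepsilon N/D)=O(\tau)$. Moreover $|S|=O(K^2\tau/\lambda')=O(qN)$, so the players can write down all $O(NK^8)$ edges incident to $S$. As in the proof of Lemma \ref{lem: phase}, an independent set $I\subseteq S$ of $G$ that minimises $H(\Res(I),\Res(I))$ leaves $O(ND/K)$ edges.
\end{proof}

\end{document}
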